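\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\arabic{enumi})}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sym}{Sym}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\frakg}{\mathfrak g}
\newcommand{\frakk}{\mathfrak k}
\newcommand{\frakp}{\mathfrak p}
\newcommand{\calC}{\mathcal C}
\newcommand{\calR}{\mathcal R}
\newcommand{\calS}{\mathcal S}
\newcommand{\U}{\mathrm U}
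\newcommand{\bs}{\backslash}

\title{On the Kodaira dimension of locally symmetric varieties of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the quotient of an irreducible bounded symmetric domain of large dimension by an arbitrary lattice is of general type, with one proviso.
For $\U(p,q)$ with $q\leq 25$, the lattice is assumed to be arithmetic, and the bound on the dimension depends on the degree of its trace field.
Our methods are Kiselman's minimum principle for commuting vector fields and a volume estimate for the fixed loci of torsion elements.
In particular, every noncompact arithmetic quotient of an irreducible domain is of general type once its dimension exceeds an absolute constant. This includes ball quotients over all imaginary quadratic fields.
\end{abstract}
\maketitle

\section{Introduction}

Let $D$ be an irreducible bounded symmetric domain and $\Gamma\subset\Aut(D)$ an arithmetic lattice.
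A basic question about the quasi-projective variety $\Gamma\bs D$ is whether it is of general type.
This holds after passing to a sufficiently small subgroup of $\Gamma$ \cite{AMRT,Mum77}.
For $\Gamma$ itself, the cusps and the torsion elements obstruct the extension of pluricanonical forms, and the answer is often negative in small dimension.

Positive answers in large dimension have been found family by family.
Siegel modular varieties were treated by Freitag, Tai and Mumford \cite{Fre,Tai82,Mum83,Tai93}.
After the work of Gritsenko-Hulek-Sankaran \cite{GHS07,GHS08}, Ma \cite{Ma} proved that the modular variety of an integral lattice of signature $(2,n)$ is of general type for $n\geq109$.
For unitary groups, Maeda \cite{Mae} estimated the obstruction from reflections, and Horinaga \cite{Hor} determined the Arthur packets containing a unitary lowest weight representation.
The latter result governs the existence of modular forms of low weight.
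Horinaga-Maeda-Yamauchi \cite{HMY} applied it to ball quotients of large even dimension over imaginary quadratic fields of odd discriminant less than $-3$.
Horinaga-Maeda have recently studied further unitary Shimura varieties \cite{HM1} and modular varieties of tube type \cite{HM2}.
This line of work rests on volume formulas and lifting constructions for particular arithmetic groups.
Here we give one geometric argument that applies to all classical domains, to compact and noncompact quotients, and to lattices with torsion.

We use the standard names for the classical domains.
The types $\mathrm I_{p,q}$ with $p\geq q$, $\mathrm{II}_m$, $\mathrm{III}_r$ and $\mathrm{IV}_n$ correspond to $\U(p,q)$, $\mathrm{SO}^*(2m)$, $\mathrm{Sp}_{2r}(\bbR)$ and $\mathrm O(n,2)$.
The ball is $\mathrm I_{p,1}$.
The trace field of $\Gamma$ is generated by the numbers $\tr\Ad(\gamma)$ with $\gamma\in\Gamma$.

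\begin{thm}[Theorem \ref{main}]\label{intro}
Let $\Gamma\subset\Aut(D)$ be a lattice.
Then $\Gamma\bs D$ is of general type in each of the following cases.
\begin{enumerate}
\item $D$ is of type $\mathrm I_{p,q}$ with $q\geq26$, of type $\mathrm{II}_m$ with $m\geq39$, or of type $\mathrm{III}_r$ with $r\geq50$.
\item $D$ is of type $\mathrm{IV}_n$ with $n\geq n_0$, where $n_0$ is an absolute constant.
\item $D$ is of type $\mathrm I_{p,q}$ with $q\leq25$, the lattice $\Gamma$ is arithmetic with trace field of degree at most $d$, and $p\geq p_0(d)$, where $p_0(d)$ depends only on $d$.
\end{enumerate}
\end{thm}

A noncocompact arithmetic lattice in $\Aut(D)$ has trace field $\bbQ$, and the two exceptional domains have bounded dimension.
Hence we obtain the following.

\begin{cor}\label{noncompact}
There is an absolute constant $n_1$ such that every noncompact arithmetic quotient of an irreducible bounded symmetric domain of dimension at least $n_1$ is of general type.
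\end{cor}

In particular, the conclusion of \cite{HMY} for large dimension holds in both parities, over every imaginary quadratic field, and for every arithmetic group.
Corollary \ref{noncompact} overlaps with the works above for the groups they treat, and their numerical bounds can be much better than ours.

We finish the introduction with an outline of the proof and some remarks.
We construct a positively curved singular metric on the canonical bundle of a smooth model.
The monodromy around a boundary divisor causes trouble only if its semisimple part has age less than one.
Such a monodromy is of one of two kinds.
In the first kind, a bounded power is the exponential of a vector field lying in an invariant cone.
The fields of this kind that matter at a given point commute, so Kiselman's principle \cite{Kis} treats all of them at once (Proposition \ref{envelope}).
The second kind consists of elements of bounded order with fixed loci of bounded codimension, such as reflections.
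We show that the total volume of these loci is exponentially small compared with the volume of the quotient (Proposition \ref{volume}).

Several ingredients have known precursors.
The role of the age and the counting of Taylor coefficients come from \cite{Tai82,GHS08}.
Singular metrics and horoballs were used for torsion-free lattices by Hwang-To \cite{HT} and Bakker-Tsimerman \cite{BT}.
Envelopes with prescribed singularities are studied in \cite{RWN}.
Lemma \ref{isolated} uses a height function in the style of \cite{EMM}, and Lemma \ref{polynomial} uses the polynomial method for sets with few distances \cite{DGS}.
The endoscopic classification is not used.

We have not computed $n_0$ or $p_0(d)$.
We also do not know how to remove the dependence on $d$ in (3).
The difficulty is the presence of elements of age less than one and unbounded order.
Thus, in large dimension, the cases left open are nonarithmetic ball quotients and compact quotients of $\mathrm I_{p,q}$ with $q\leq25$ whose trace field is large relative to $p$.

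\section{Bounded symmetric domains and nonnegative vector fields}

This section fixes the notation and introduces an invariant cone of vector fields.
We show that small elements of the cone commute if their exponentials lie in $\Gamma$.

\subsection{Notation}
Let $D$ be a classical domain of large dimension $n$, and put $G=\Aut(D)$ and $\frakg=\mathrm{Lie}(G)$.
The group $G$ is connected except in the types $\mathrm I_{p,p}$ and $\mathrm{IV}_n$.
In type IV, it is $\mathrm O^+(n,2)/\{\pm1\}$.
In all cases of Theorem \ref{intro}, the lattice $\Gamma$ is arithmetic, by assumption or by \cite{Mar}.

Let $U$ be the standard complex representation and put $N=\dim U$.
It is a hermitian space of signature $(p,q)$, $(m,m)$, $(r,r)$ or $(n,2)$.
A point $x\in D$ splits $U$ into a positive part $U_x^+$ and a negative part $U_x^-$, and so defines a positive inner product.
We write $\|\cdot\|_x$ for the operator norm and $|\cdot|_x$ for the Hilbert-Schmidt norm.
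An isometry $\gamma$ of $U$ satisfies $\|\gamma^{-1}\|_x=\|\gamma\|_x$.
In type I, an element of $\frakg$ has lifts to $\mathfrak u(p,q)$, which differ by scalars.
Let $\widetilde\Gamma$ be the group of all lifts of elements of $\Gamma$ to the classical group.
In type $\mathrm I_{p,p}$, only the identity component is lifted.
The group $\widetilde\Gamma\cap\mathrm{SL}(U)$ is discrete.

The weights on $T_xD$ of a maximal torus fixing $x$ are
\begin{equation}\label{weights}
b_j+b_l'\ \ (\mathrm I),\qquad b_j+b_l,\ j<l\ \ (\mathrm{II}),\qquad b_j+b_l,\ j\leq l\ \ (\mathrm{III}),\qquad \beta\pm\theta_j\ \ (\mathrm{IV}),
\end{equation}
together with $\beta$ in type IV if $n$ is odd.
Here $b_j$ and $-b'_l$ are the weights on $U^+_x$ and $U_x^-$ in types I--III.
In type IV, they are $\pm\theta_j$ (and $0$ if $n$ is odd) and $\pm\beta$.
We normalize the invariant metric so that the tangent vector $X_B=\left(\begin{smallmatrix}0&B\\B^*&0\end{smallmatrix}\right)$ has length $|B|$.

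Let $\Omega$ be an invariant volume form.
It defines a metric on $K_D$ whose Chern form $\omega$ is positive.
For $\gamma\in G_\bbC$ and $x\in D$ with $\gamma x\in D$, put
\[
J(\gamma,x)=\log(\gamma^*\Omega/\Omega)(x).
\]
We call a $\Gamma$-invariant function $\psi\colon D\to[-\infty,0]$ \emph{admissible} if the logarithm of the density of $e^\psi\Omega$ is plurisubharmonic and not identically $-\infty$.
Admissible functions form a convex set containing $0$.

\subsection{The invariant cone}
For $\xi\in\frakg$, let $v_\xi$ be the corresponding holomorphic vector field.
The endomorphism $Q_\xi=-i\nabla v_\xi$ of the holomorphic tangent bundle is hermitian.
If $\xi=\xi_\frakk+\xi_\frakp$ is the Cartan decomposition at $x$, then $iQ_\xi(x)$ is the action of $\xi_\frakk$ on $T_xD$.
Put
\[
a_\xi=\frac1{2\pi}\tr Q_\xi,\qquad \calC=\{\xi\in\frakg\mid Q_\xi\geq0\text{ on }D\}.
\]
The closed convex cone $\calC$ is stable under $G$.
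It is the maximal invariant cone of \cite{Ols,Pan}, where the following is proved:
\begin{equation}\label{maxcone}
\text{if $v_\xi(x)=0$ and $Q_\xi(x)\geq0$ at one point $x$, then $\xi\in\calC$.}
\end{equation}

\begin{lem}\label{monotone}
Let $\xi,\eta\in\calC$.
\begin{enumerate}
\item For $c\geq0$, we have $\exp(ic\xi)D\subset D$ and $J(\exp(ic\xi),x)\leq0$.
As long as $y=\exp(-ic\xi)x$ lies in $D$, we have $\frac{d}{dc}J(\exp(-ic\xi),x)=4\pi a_\xi(y)$.
\item If $[\xi,\eta]=0$, then $a_\eta(\exp(-ic\xi)x)$ is nondecreasing in $c$.
\end{enumerate}
\end{lem}
\begin{proof}
Tangent vectors $u,u'$ carried by the flow $\exp(ic\xi)$ satisfy
\[
\frac d{dc}\langle u,u'\rangle=-2\langle Q_\xi u,u'\rangle .
\]
Thus the speed of the flow does not increase, and the flow stays in the complete manifold $D$.
Taking the trace gives the rest of (1).

The function $a_\eta$ is a moment map for $v_\eta$.
Its derivative along $\exp(ic\xi)$ is therefore a negative constant times $h=\Re\langle v_\xi,v_\eta\rangle$, and we must show $h\geq0$.
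Both fields are carried by the flow, and their commutation means $Q_\xi v_\eta=Q_\eta v_\xi$.
Hence
\[
\frac{dh}{dc}=-2\Re\langle v_\xi,Q_\xi v_\eta\rangle=-2\langle v_\xi,Q_\eta v_\xi\rangle\leq0.
\]
The lengths $|v_\xi|$ and $|v_\eta|$ do not increase.
Since $a_\xi\geq0$, we also have $\int_0^\infty|v_\xi|^2dc<\infty$.
Thus $h$ decreases to $0$, which proves (2).
\end{proof}

\begin{lem}\label{norm}
Put $\kappa=2\pi/q$, $3\pi/(m-1)$, $4\pi/(r+1)$ or $6\pi/n$ in type $\mathrm I$, $\mathrm{II}$, $\mathrm{III}$ or $\mathrm{IV}$, respectively.
For $\xi\in\calC$ and $x\in D$, some lift of $\xi$ satisfies $\|\xi\|_x\leq\kappa a_\xi(x)$.
For nilpotent $\xi\in\calC$ in type $\mathrm I$, one may take $\kappa=4\pi/(p+q)$.
\end{lem}
\begin{proof}
Write $Q=Q_\xi(x)$.
Choose strongly orthogonal copies of $\mathfrak{sl}_2(\bbR)$ whose sum contains $\xi_\frakp$, and let $\pm c_j$ be the eigenvalues of the $j$-th component of $\xi_\frakp$.
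The projection of $\xi$ to the $j$-th copy is nonnegative on the corresponding disc.
In $\mathfrak{sl}_2(\bbR)$, this means that $2|c_j|$ is at most the value of $Q$ on the unit tangent vector of that disc.
Hence $\|\xi_\frakp\|\leq\|Q\|/2$ in types I--III, and $\|\xi_\frakp\|\leq\|Q\|$ in type IV.

From \eqref{weights} and $Q\geq0$, we obtain the following bounds, for a suitable lift in type I:
\[
\begin{array}{c|cccc}
&\mathrm I&\mathrm{II}&\mathrm{III}&\mathrm{IV}\\\hline
\|\xi_\frakk\|\leq&\|Q\|/2&\|Q\|&\|Q\|/2&\tr Q/n\\
\|Q\|\leq&\tr Q/q&\tr Q/(m-1)&2\tr Q/(r+1)&2\tr Q/n
\end{array}
\]
The first assertion follows.

For the second, take the nilpotent lift and orthonormal bases in which $\xi_\frakp$ is diagonal.
Let $b_j$ and $-b_j'$, for $j\leq q$, be the diagonal entries of $-i\xi_\frakk$ on the $j$-th disc.
Then $2|c_j|\leq b_j+b_j'$, and $\tr\xi^2=0$ gives
\[
|\xi_\frakk|^2=2\sum_j c_j^2\leq\sum_j(b_j^2+b_j'^2)\leq|\xi_\frakk|^2 .
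\]
Hence $b_j=b_j'=|c_j|$, and all other entries of $\xi_\frakk$ vanish.
Thus $\tr Q=(p+q)\sum b_j$ and $\|\xi\|\leq2\max b_j$.
\end{proof}

In particular, $\{\xi\in\calC\mid a_\xi(x)=1\}$ is compact and $\calC$ contains no line.
It follows that $a_\xi(x')/a_\xi(x)\to1$ as $x'\to x$, uniformly in $\xi\in\calC\setminus\{0\}$.

\subsection{Small elements of $\Gamma$}
The first part of the next lemma is the Zassenhaus lemma, with a constant independent of the dimension.

\begin{lem}\label{zassenhaus}
\begin{enumerate}
\item Finitely many elements $\gamma\in\widetilde\Gamma$ with $\|\gamma-1\|_x\leq e^{1/4}-1$ generate a nilpotent group.
\item Let $\gamma,c,z$ be invertible matrices such that $c\gamma c^{-1}=z\gamma$ and $z$ commutes with $\gamma$ and $c$.
If the eigenvalues of $\gamma$ have positive real part, then $z$ is unipotent.
\end{enumerate}
\end{lem}
\begin{proof}
If $\gamma$ and $c$ satisfy the bound in (1), then
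\[
\|[\gamma,c]-1\|\leq2\|\gamma-1\|\,\|c-1\|\,\|\gamma\|\,\|c\|\leq0.94\,\|c-1\|.
\]
Long iterated commutators of the generators are therefore trivial, by discreteness.
This proves (1).
On the generalized $\zeta$-eigenspace of $z$, we have $\tr\gamma=\zeta\tr\gamma$ and $\tr\gamma\neq0$.
This proves (2).
\end{proof}

\begin{lem}\label{commute}
Let $\xi_1,\xi_2\in\calC$ satisfy $\exp\xi_j\in\Gamma$.
If both have lifts with $\|\xi_j\|_x\leq1/4$, then $[\xi_1,\xi_2]=0$.
\end{lem}
\begin{proof}
The exponentials $\gamma_1,\gamma_2$ of the lifts generate a nilpotent group.
Let $c$ lie in its second center, and write $c\gamma_jc^{-1}=z\gamma_j$ with $z$ central.
Then $z$ is unipotent.
Taking the principal logarithm of $c^k\gamma_jc^{-k}=z^k\gamma_j$ gives
\[
\Ad(c^k)\xi_j=\xi_j+k\log z\qquad(k\in\mathbb Z).
\]
Hence $\pm\log z\in\calC$, and so $z=1$.
The second center thus equals the center, and the group is abelian.
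The principal logarithms of $\gamma_1$ and $\gamma_2$ then commute.
\end{proof}

\section{Singular metrics on the canonical bundle}

We now construct two admissible functions, one for each kind of monodromy described in the introduction.

\subsection{The minimum principle}

\begin{prop}\label{envelope}
Let $\calS$ be a $\Gamma$-stable set of nonzero elements $\xi\in\calC$ with $\exp\xi\in\Gamma$.
Suppose that, for all $\xi\in\calS$ and $x\in D$, some lift satisfies $\|\xi\|_x\leq\kappa a_\xi(x)$.
If $0<t<1/(4\kappa)$, there is an admissible function $\psi$ such that
\begin{equation}\label{decay}
\psi(x)\leq J(\exp(-ic\xi),x)-4\pi tc
\end{equation}
for all $\xi\in\calS$, $c\geq0$ and $x\in D$ with $\exp(-ic\xi)x\in D$.
\end{prop}
\begin{proof}
Let $\Xi=\{\xi_1,\ldots,\xi_k\}\subset\calS$ be a commuting set.
For $c\in\bbR_{\geq0}^k$, put $\gamma_c=\exp(-i\sum c_j\xi_j)$.
By Lemma \ref{monotone}, the set $B_x=\{c\mid\gamma_cx\in D\}$ is stable under decreasing any coordinate.
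Define
\[
\varphi_x(c)=J(\gamma_c,x)-4\pi t\sum_jc_j,\qquad\psi_\Xi(x)=\inf_{c\in B_x}\varphi_x(c)\leq0.
\]
The derivative $\partial_j\varphi_x(c)=4\pi(a_{\xi_j}(\gamma_cx)-t)$ is nondecreasing in every variable.
This has two consequences.
\begin{itemize}
\item[(a)] The value $\psi_\Xi(x)$ does not change if we delete an element $\xi_j$ with $a_{\xi_j}(x)\geq t$.
\item[(b)] We have $\psi_\Xi\geq\sum_j\psi_{\{\xi_j\}}$.
\end{itemize}

Consider the set of $(\zeta,x)\in\bbC^k\times D$ such that $\Im\zeta_j<0$ for all $j$ and $\exp(\sum\zeta_j\xi_j)x\in D$.
It is pseudoconvex, because $D$ is locally Stein in its compact dual.
It is invariant under real translations of $\zeta$, and its fibers over $D$ are connected.
On this set, the logarithm of the density of $\exp(\sum\zeta_j\xi_j)^*\Omega$ at $x$, plus $4\pi t\sum\Im\zeta_j$, is plurisubharmonic and independent of $\Re\zeta$.
Kiselman's minimum principle \cite{Kis} says that the infimum of such a function over $\zeta$ is plurisubharmonic or identically $-\infty$.
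This infimum is the logarithm of the density of $e^{\psi_\Xi}\Omega$.

The adjoint orbit of a nonzero $\xi$ is unbounded, so $a_\xi$ is unbounded by the hypothesis on norms.
By (a), the function $\psi_{\{\xi\}}$ vanishes somewhere, and it is therefore finite almost everywhere.
By (b), so is $\psi_\Xi$.

For $x_0\in D$, the set $\Xi_0=\{\xi\in\calS\mid a_\xi(x_0)\leq1/(4\kappa)\}$ is finite by discreteness.
It commutes by Lemma \ref{commute}.
We may thus define
\[
\psi(x)=\psi_{\Xi(x)}(x),\qquad\Xi(x)=\{\xi\in\calS\mid a_\xi(x)<t\}.
\]
This function is $\Gamma$-invariant.
For $x$ near $x_0$, we have $\Xi(x)\subset\Xi_0$, and so $\psi(x)=\psi_{\Xi_0}(x)$ by (a).
Hence $\psi$ is admissible.
The inequality \eqref{decay} holds by definition if $\xi\in\Xi(x)$.
Otherwise, its right side is nonnegative.
\end{proof}

\subsection{Volume of fixed loci}\label{fixed}
In the rest of this section, $D$ is of type IV, or of type I with $q\leq25$.
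Fix an integer $M\geq2$.
Let $\calR\subset\widetilde\Gamma\setminus\{1\}$ be a conjugation-stable set whose elements $g$ satisfy the following conditions.
\begin{itemize}
\item[(R1)] The space $W_g=(g-1)U$ is positive definite, of dimension at most $M$.
\item[(R2)] Every element of $\widetilde\Gamma$ acting trivially on $W_g^\perp$ has order at most $M$.
\end{itemize}
In particular, $g$ has order at most $M$.
Its fixed locus is the domain $Z_g=\{x\mid W_g\subset U_x^+\}$ attached to $W_g^\perp$.
Constants $C,c>0$ and implied constants depend only on $M$, and $N$ is large in terms of $M$.

Let $\Gamma'$ be a neat normal subgroup of finite index in $\Gamma$, contained in the identity component.
Let $\Lambda_g$ be the centralizer of $g$ in $\Gamma'$.
It is an arithmetic lattice acting freely on $Z_g$.
The set $\calR$ consists of finitely many $\Gamma'$-orbits.

\begin{prop}\label{volume}
We have
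\[
\sum_{g\in\calR/\Gamma'}\vol(\Lambda_g\bs Z_g)\leq e^{-cN}\vol(\Gamma'\bs D).
\]
\end{prop}

A tube of fixed radius around $Z_g$ has exponentially large volume, so the point is to bound the overlap of such tubes.
We say that $g$ is \emph{$\eta$-isolated at $x$} if $|h-g|_x\geq\eta$ for every $\widetilde\Gamma$-conjugate $h\neq g$ of $g$.

\begin{lem}\label{isolated}
There is $\eta>0$, depending only on $M$, such that every $g\in\calR$ is $\eta$-isolated on a subset of $\Lambda_g\bs Z_g$ of relative measure at least $4^{-\sqrt N}$.
\end{lem}
\begin{proof}
Write $W=W_g$ and $Z=Z_g$.
Let $e$ be the order of $g$, and let $P$ be the orthogonal projection to $W$.
For $x\in Z$, the element $g$ preserves the norm at $x$, the projection $P$ is orthogonal for that norm, and the norm on $W$ does not depend on $x$.
Fix a small constant $\eta_0>0$.
Let $\mathcal N$ be the set of conjugates $h\neq g$ with $|P(h-g)P|\leq\eta_0$.
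For $h\in\mathcal N$ and $x\in Z$, put
\[
u_h(x)=\eta_0^{-2}\,|(1-P)hP|_x^2 .
\]

\emph{Step 1. If $u_h(x)\leq1$, then $|h-g|_x\leq C_1\eta_0$ and $u_h(x)>0$.}
Indeed, $|(h-g)P|\leq2\eta_0$, and $g-1$ has a bounded inverse on $W$.
Hence $W_h=(h-1)W$ is within $O(\eta_0)$ of $W$.
The orthogonal projection $P_h$ to $W_h$ is then within $O(\eta_0)$ of $P$, and $h$ is bounded.
Now use $(h-g)(1-P)=(h-1)P_h(1-P)$.
If $u_h(x)=0$, then $W_h=W$.
In this case $hg^{-1}$ is close to $1$ and has order at most $M$ by (R2), which forces $h=g$.

\emph{Step 2. For $x\in Z$, we have}
\begin{equation}\label{doubling}
\#\{h\in\mathcal N\mid u_h(x)\leq1\}\leq C\bigl(1+\#\{h\in\mathcal N\mid u_h(x)\leq1/16\}\bigr).
\end{equation}
Let $\mathcal H$ be the finite set of conjugates $h$ of $g$ with $|h-g|_x\leq C_1\eta_0$, including $g$.
By Lemma \ref{zassenhaus}, the elements $hg^{-1}$ generate a nilpotent group $\Lambda$, which is normalized by $g$.

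We first show that the spaces $W_h$ span a space of bounded dimension.
Let $I\subset U$ be maximal among the isotropic subspaces stable under $\Lambda$ and $g$.
By (R1), every $h\in\mathcal H$ acts trivially on $I$, so $W_h\subset I^\perp$.
Every subspace of $\overline U=I^\perp/I$ stable under $\Lambda$ and $g$ is nondegenerate.
Thus $\overline U$ is completely reducible under $\langle\Lambda,g\rangle$, and hence under $\Lambda$.
By Lemma \ref{zassenhaus} (2), on each irreducible constituent the second center of the image of $\Lambda$ is central.
So this image is abelian, and $\overline U$ is a direct sum of weight spaces for $\Lambda$.

All elements of $\mathcal H$ permute the weight spaces in the same way.
The sum $\overline U'$ of those moved by $g$ has dimension at most $2M$.
On any other weight space, $h$ is $g$ times a scalar close to $1$.
This scalar is $1$, since $h^e=g^e=1$.
Hence $(h-1)\overline U\subset\overline U'+(g-1)\overline U$.
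It follows that all $W_h$ lie in one space $W'$ of dimension at most $3M+25$.

The operator $h-1$ takes values in $W'$ and vanishes on $W'^\perp$.
Therefore $\mathcal H$ lies in an affine space of bounded dimension.
By the pigeonhole principle, there is a subset $\mathcal H'$ of diameter at most $\eta_0/100$ with $\#\mathcal H\leq C\,\#\mathcal H'$.
Fix $h_0\in\mathcal H'$.
For $h\in\mathcal H'$, the conjugate of $g$ by $h_0^{-1}h$ is within $\eta_0/4$ of $g$.
To prove \eqref{doubling}, it remains to see that these conjugates are distinct.
If $h$ and $h'$ give the same one, then $z=h^{-1}h'$ commutes with $g$.
From $(hz)^e=h^e=1$, we obtain
\[
1=\prod_{j=e-1}^{0}h^{-j}zh^j=1+e(z-1)+O(\eta_0|z-1|).
\]
Hence $z=1$.

\emph{Step 3.}
Let $\Delta$ be the Laplacian of $Z$, and let $p'\geq N-M-25$ be the positive index of $W^\perp$.
For $v=v_++v_-\in W^\perp$, consider the function $u(x)=\|v\|_x^2$ on $Z$.
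Along the geodesic with velocity $X_B$, we have $u'=-2\langle X_Bv,v\rangle_x$ and $u''=4\|X_Bv\|_x^2$.
Summing over an orthonormal basis gives
\[
|\nabla u|^2\leq16u\|v_-\|^2,\qquad 4\bigl(p'\|v_-\|^2+\|v_+\|^2\bigr)\leq\Delta u\leq8Nu .
\]
Each $u_h$ is a sum of such functions.
By the Cauchy-Schwarz inequality,
\[
|\nabla u_h|\leq4u_h,\qquad 2u_h+\frac{p'}8\frac{|\nabla u_h|^2}{u_h}\leq\Delta u_h\leq8Nu_h .
\]
Put $\sigma=\lfloor\sqrt N\rfloor$.
Since $\sigma+1\leq p'/8$, we obtain $\Delta(u_h^{-\sigma})\leq-2\sigma u_h^{-\sigma}$.

Choose a smooth cutoff $\chi$ with values in $[0,1]$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$.
Put
\[
F=\sum_{h\in\mathcal N}\chi(u_h)u_h^{-\sigma}.
\]
By Step 1, this is a smooth function on $\Lambda_g\bs Z$.
By \eqref{doubling}, the number of $h$ with $u_h\leq1$ is at most $C(1+16^{-\sigma}F)$.
A term with $1/2\leq u_h\leq1$ is at most $2^\sigma$, and its Laplacian is $O(\sigma^2N2^\sigma)$.
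For large $N$, it follows that
\[
\Delta F\leq3^\sigma-F,
\]
and that the vector field $\nabla F/(1+F)$ is bounded.
The divergence of this field is at most $(3^\sigma-F)/(1+F)$.
Since $\Lambda_g\bs Z$ is complete and has finite volume, integration against cutoff functions shows that the last function has nonnegative mean.
Equivalently, the mean of $(1+3^\sigma)/(1+F)$ is at least $1$.
Hence $F\leq2\cdot3^\sigma+1\leq4^\sigma$ on a set of relative measure at least $1/(2+2\cdot3^\sigma)\geq4^{-\sigma}$.
On this set, all $u_h$ are at least $1/4$.
The lemma follows with $\eta=\eta_0/2$.
\end{proof}

\begin{lem}\label{polynomial}
For $\eta>0$, there are $\delta>0$ and $A$, depending only on $M$ and $\eta$, with the following property.
For every $y\in D$, at most $N^A$ elements $g\in\calR$ with $\|g\|_y\leq e^{2\delta}$ are $\eta$-isolated at $y$.
\end{lem}
\begin{proof}
Let $g,h$ be two such elements, and let $H$ be the group they generate.
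For $w\in H$, the operator $w-1$ takes values in $W_g+W_h$ and vanishes on its orthogonal complement.
Thus $H$ lies in an affine space of dimension at most $4M^2$.
There is $L=L(M,\eta)$ such that the part of this space with $\|w\|_y\leq2$ is covered by $L$ sets of diameter $\eta/100$.

Choose $\delta$ with $e^{2\delta L}\leq2$.
If two words $w,w'$ of length at most $L$ lie in the same set, then conjugation by $w^{-1}w'$ moves $g$ and $h$ by less than $\eta$.
By isolation, $w^{-1}w'$ is central in $H$.
The ball of radius $L$ in $H$ modulo its center therefore has at most $L$ elements, so it is the whole quotient.
By Schur's theorem, the commutator subgroup of $H$ has bounded order.
The abelianization has order at most $M^2$, so $H$ has bounded order.

Consequently, if $g\neq h$, then $\tr(hg^{-1}-1)$ lies in a finite set $\mathcal T\subset\bbC\setminus\{0\}$ depending only on $M$ and $\eta$.
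The polynomial
\[
T\longmapsto\prod_{a\in\mathcal T}\bigl(\tr(Tg^{-1}-1)-a\bigr)
\]
on $\mathrm{End}(U)$ is nonzero at $g$ and vanishes at every other $h$ under consideration.
These polynomials are linearly independent, so their number is at most $(N^2+1)^{\#\mathcal T}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{volume}]
Take $\eta$ from Lemma \ref{isolated}, and take $\delta$ from Lemma \ref{polynomial} applied to $\eta/2$.
Let $T_g$ be the set of points $y=\exp_x(X_v)$ such that $g$ is $\eta$-isolated at $x\in Z_g$ and $X_v$ is normal to $Z_g$ with $\delta/2\leq|v|\leq\delta$.
At such a point, $\|g\|_y\leq e^{2\delta}$ and $g$ is $\eta/2$-isolated.
Hence every $y$ lies in at most $N^A$ of the sets $T_g$.
Unfolding gives
\[
\sum_{g\in\calR/\Gamma'}\vol(\Lambda_g\bs T_g)\leq N^A\vol(\Gamma'\bs D).
\]

The normal exponential map of $Z_g$ is a diffeomorphism.
Here $v$ maps $U_x^-$ to $W_g$, and the operator $(\operatorname{ad}X_v)^2$ acts on $T_xZ_g$ by $X_B\mapsto X_{Bv^*v}$.
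The Jacobian is therefore at least $\cosh(\|v\|)^{p'}$, where $\|v\|\geq|v|/5$ and $p'\geq N-M-25$.
The codimension of $Z_g$ is bounded, so Lemma \ref{isolated} gives
\[
\vol(\Lambda_g\bs T_g)\geq c\,e^{cN}4^{-\sqrt N}\vol(\Lambda_g\bs Z_g).
\]
The proposition follows after decreasing $c$.
\end{proof}

\subsection{Cusp forms vanishing along the fixed loci}

\begin{prop}\label{vanishing}
Let $t$ be a positive integer, and let $N$ be large in terms of $M$ and $t$.
There is an admissible function $\psi$ such that, for every $g\in\calR$, the function $e^\psi\dist(\cdot,Z_g)^{-2t}$ is locally bounded.
\end{prop}
\begin{proof}
Let $S_k$ be the space of cusp forms for $\Gamma'$ with values in $K_D^k$.
Their pointwise norms are bounded.
By \cite[\S3]{Mum77},
\[
\dim S_k=(1+o(1))\frac{k^n}{n!}\int_{\Gamma'\bs D}\omega^n\qquad(k\to\infty).
\]

Fix $g\in\calR$.
Put $Z'=\Lambda_g\bs Z_g$, and let $\mathcal E$ be its conormal bundle, of rank $c_g\leq25M$.
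If a form in $S_k$ vanishes to order $j$ along $Z_g$, its leading Taylor coefficient is a section of $K_D^k\otimes\Sym^j\mathcal E$ on $Z'$.
This section is bounded, by the Cauchy estimates.
It therefore extends to the canonical extension on a smooth toroidal compactification of $Z'$ \cite{Mum77}.
Thus vanishing to order $tk$ imposes at most $h^0(k\mathcal L)$ conditions, where $\mathcal L$ is the canonical extension of $K_D+t\,\mathcal O(1)$ on $\mathbb P(\mathcal O\oplus\mathcal E)$.

The bundles $K_D$ and $\mathcal E$ have semipositive curvature, and their metrics have logarithmic growth.
Hence $\mathcal L$ is nef, and its degree is computed by the Chern forms (\cite{Mum77} and \cite[Theorem 5.20]{Kol}).
We have $\omega=\lambda\omega_0$, where $\omega_0$ is the K\"ahler form of our metric and $\lambda\asymp N$.
The Chern form of $\mathcal O(1)$ is the sum of the Fubini-Study form on the fibers and a horizontal form between $0$ and $C\omega_0$.
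Since $n\leq25N$, we obtain
\[
(\mathcal L^n)\leq\binom n{c_g}t^{c_g}\Bigl(1+\frac{Ct}{N}\Bigr)^n\int_{Z'}\omega^{n-c_g}\leq C(t)N^{C}\,n!\,\lambda^n\vol(Z').
\]
On the other hand, $\int_{\Gamma'\bs D}\omega^n=n!\lambda^n\vol(\Gamma'\bs D)$, and $h^0(k\mathcal L)=(\mathcal L^n)k^n/n!+o(k^n)$.
By Proposition \ref{volume}, the total number of conditions over $\calR/\Gamma'$ is less than $\dim S_k$ for large $N$ and then large $k$.

So some nonzero $\phi\in S_k$ vanishes to order at least $tk$ along every $Z_g$.
Scale $\phi$ so that its pointwise norm is at most $1$.
Then the average of $k^{-1}\log\|\gamma^*\phi\|^2$ over $\gamma\in\Gamma'\bs\Gamma$ has the required properties.
\end{proof}

\section{Local monodromy and main theorem}

We next describe the boundary divisors of a smooth model through their monodromy, and state the main theorem in its precise form.

\subsection{Local monodromy}\label{monodromy}
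Let $X^\circ\subset\Gamma\bs D$ be the image of the set of points with trivial stabilizer.
Choose a smooth projective variety $Y$ containing $X^\circ$ as the complement of a normal crossing divisor.
At a smooth point of this divisor, choose coordinates $(z,w)$ in which it is given by $z=0$.
Put $z=e^{2\pi i\tau}$ and $\mu=|d\tau\,dw|^2$, so that $|z|^2\mu$ is a smooth volume form on $Y$.
The inclusion of the punctured neighborhood in $X^\circ$ lifts to a holomorphic map $f(\tau,w)$ with values in $D$, and
\[
f(\tau+1,w)=\gamma f(\tau,w)\qquad\text{for some }\gamma\in\Gamma .
\]

We use the monodromy theorem, the nilpotent orbit theorem and the $\mathrm{SL}_2$-orbit theorem \cite[(4.5), (4.12), (5.13)]{Sch}; see also \cite[Chapter III]{AMRT}.
They give the following.
\begin{itemize}
\item We have $\gamma=s\exp\nu$, where $s\in G$ has finite order $e$, and $\nu\in\frakg$ is nilpotent and fixed by $s$.
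\item For large $y_0$, the map $b=\exp(-(\tau-iy_0)\nu)f$ is holomorphic in $(z^{1/e},w)$ near $(0,0)$, and $x_0=b(0,0)$ lies in $D$.
\item If $\nu\neq0$, it generates the translations $\tau\mapsto\tau+c$ of an equivariant holomorphic embedding of the upper half plane in $D$.
\end{itemize}
By the last property, $\nu$ is a limit of elements as in \eqref{maxcone}.
Hence $\nu\in\calC$.

We have $b(\tau+1,w)=s\,b(\tau,w)$, so $s$ fixes $x_0$.
Choose Harish-Chandra coordinates $x_1,\ldots,x_n$ centered at $x_0$ in which $s$ is diagonal.
Write its eigenvalues as $e^{2\pi i\alpha_j}$ with $0\leq\alpha_j<1$, and put $\age(s)=\sum_j\alpha_j$.
Then
\begin{equation}\label{expansion}
x_j\circ b=z^{\alpha_j}\cdot(\text{a holomorphic function of }(z,w)).
\end{equation}

\begin{lem}\label{local}
The following estimates hold near $(z,w)=(0,0)$.
\begin{enumerate}
\item We have $f^*\Omega\ll|z|^{2\age(s)}\mu$.
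If $\gamma=1$, then $f^*\Omega\ll|z|^2\mu$.
\item Suppose that $\xi_0\in\calC$ commutes with $\nu$ and is diagonal in the coordinates $x_j$, with weights $2\pi\beta_j$ satisfying $0\leq\beta_j\leq\alpha_j$.
Put $\xi=\xi_0+\nu$.
If $\psi$ satisfies \eqref{decay} for the element $\ell\xi$, where $\ell>0$, then $f^*(e^\psi\Omega)\ll|z|^{2t/\ell}\mu$.
\item If $\nu=0$, the distance from $f$ to the fixed locus of $s$ is $O(|z|^{1/e})$.
\end{enumerate}
\end{lem}
\begin{proof}
The differential of $f$ is the image of $db+v_\nu(b)\,d\tau$ under $\exp((\tau-iy_0)\nu)$.
This map does not increase $\Omega$, by Lemma \ref{monotone}.
The field $v_\nu$ is $s$-invariant, so the $j$-th component of $v_\nu(b)$ has the form \eqref{expansion}.
Hence, in the frame $(d\tau,dw)$, the $j$-th row of $db+v_\nu(b)\,d\tau$ is $O(|z|^{\alpha_j})$.
This proves the first part of (1).
If $\gamma=1$, then $f=b$ is holomorphic in $(z,w)$, which gives the second part.
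The assertion (3) follows from \eqref{expansion}.

For (2), take $y_1>y_0$ and put $b_1=\exp(-(\tau-iy_1)\xi_0)b$.
By \eqref{expansion}, the coordinates of $b_1$ and their derivatives in $\tau$ and $w$ are bounded.
Those with $\beta_j=0$ agree with the coordinates of $b$, and the others are $O(e^{-2\pi\beta_jy_1})$.
For large $y_1$, the map $b_1$ therefore takes values in a compact subset of $D$.
So does
\[
b_2=\exp(i(y_1-y_0)\nu)b_1=\exp(-(\tau-iy_1)\xi)f .
\]
Apply \eqref{decay} to $\ell\xi$ with $c=(\Im\tau-y_1)/\ell$.
The real flow of $\xi$ preserves $\Omega$, so
\[
f^*(e^\psi\Omega)\ll e^{-4\pi tc}\,\bigl|\det(db_2+v_\xi(b_2)\,d\tau)\bigr|^2\mu\ll|z|^{2t/\ell}\mu .\qedhere
\]
\end{proof}

\subsection{Elements of age less than one}

\begin{lem}\label{age}
Let $s$ be as above, and suppose that $\age(s)<1$.
\begin{enumerate}
\item In types $\mathrm I$--$\mathrm{III}$, we have $s=\exp\xi_0$, where $\xi_0\in\calC$ is diagonal with weights $2\pi\alpha_j$.
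\item In type $\mathrm{IV}$, we have $s=s_0\exp\xi_0$.
Here $s_0$ is either $1$ or the reflection in a positive vector, it commutes with $\xi_0$, and $\xi_0\in\calC$ is diagonal with weights $2\pi\beta_j$ satisfying $0\leq\beta_j\leq\alpha_j$.
\end{enumerate}
In both cases, the coordinates $x_j$ are suitably chosen.
If the constant of Lemma \ref{norm} satisfies $\kappa<1/4$, then $\xi_0$ commutes with $\nu$.
\end{lem}
\begin{proof}
In type $\mathrm I_{p,p}$, an element outside the identity component interchanges the two factors of $T_{x_0}D=\bbC^p\otimes\bbC^p$.
It then has $\binom p2$ pairs of opposite eigenvalues, and each pair contributes at least $1/2$ to the age.
So in (1), the element $s$ lies in a maximal torus, and the $\alpha_j$ are indexed by the weights \eqref{weights}.
Suppose that four distinct weights satisfy $\mu_1+\mu_2=\mu_3+\mu_4$.
Then $\alpha_{\mu_1}+\alpha_{\mu_2}-\alpha_{\mu_3}-\alpha_{\mu_4}$ is an integer of absolute value less than $1$, hence zero.
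Such relations span all linear relations among the weights.
Thus some $\xi_0$ in the Lie algebra of the torus has the weights $2\pi\alpha_j$.
It satisfies $\exp\xi_0=s$, and it lies in $\calC$ by \eqref{maxcone}.

In (2), choose the lift of $s$ that rotates the negative plane by $2\pi\beta$ with $0\leq\beta<1/2$.
Let $A\in\mathrm O(n)$ be its positive part.
A pair of conjugate nonreal eigenvalues of $A$ gives two numbers $\alpha,\alpha'$ with $\alpha+\alpha'\equiv2\beta\pmod1$.
Their sum is less than $1$, so they are $\beta\pm\theta$ with $|\theta|\leq\beta$.
An eigenvalue $1$ of $A$ gives $\alpha=\beta$.
An eigenvalue $-1$ gives $\alpha=\beta+1/2$, so it occurs at most once.
This proves (2), again by \eqref{maxcone}.

Finally, $a_{\xi_0}(x_0)<1$.
If $\kappa<1/4$, the eigenvalues of $\operatorname{ad}\xi_0$ have absolute value less than $1/2$.
Since $s^2=\exp(2\xi_0)$ fixes $\nu$, we obtain $[\xi_0,\nu]=0$.
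\end{proof}

The degree of the trace field enters only through the next lemma.

\begin{lem}\label{galois}
Let $F$ be a number field of degree at most $d$.
Let $s\in\U(p,q)$ be such that $\Ad(s)$ has finite order and its characteristic polynomial has coefficients in $F$.
Suppose that the eigenvalues of $s$ satisfy $\sum_j|\lambda_j-1|\leq A$.
Then there is $M=M(A,d)$ such that $\Ad(s)$ has order at most $M$ and all but at most $M$ of the $\lambda_j$ are equal.
\end{lem}
\begin{proof}
The ratios $\lambda_j/\lambda_l$ form a multiset of roots of unity that is stable under $\mathrm{Gal}(\overline\bbQ/F)$.
Moreover,
\[
\sum_{j,l}|\lambda_j/\lambda_l-1|^2\leq8AN.
\]
For a root of unity $\zeta\neq1$, the product of $|\zeta'-1|$ over its conjugates over $\bbQ$ is at least $1$, and each factor is at most $2$.
At least a proportion $1/d$ of them are conjugate to $\zeta$ over $F$.
The geometric mean of $|\zeta'-1|$ over the latter is therefore at least $2^{1-d}$.
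Hence at most $8A4^{d-1}N$ pairs $(j,l)$ have $\lambda_j\neq\lambda_l$.

If the largest multiplicity of an eigenvalue is $N-k$, there are at least $Nk$ such pairs.
Thus $k$ is bounded.
There are at most $(k+1)^2$ distinct ratios, so each has bounded degree over $\bbQ$, and hence bounded order.
\end{proof}

\subsection{Main theorem}

\begin{thm}\label{main}
Let $D$ and $\Gamma$ be as in one of the cases of Theorem \ref{intro}.
Then $K_Y$ has a singular hermitian metric whose curvature current is positive on $Y$ and dominates a positive multiple of $\omega$ on $X^\circ$.
In particular, $K_Y$ is big, and $\Gamma\bs D$ is of general type.
\end{thm}

The last assertion follows from the first by Boucksom's theorem \cite[Theorem 1.2]{Bou}.
That theorem gives $\vol(K_Y)\geq\int_YT_{\mathrm{ac}}^n$ for every closed positive current $T$ in $c_1(K_Y)$, where $T_{\mathrm{ac}}$ is the absolutely continuous part.

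\section{Proof of main theorem}

\subsection{Reduction to an estimate at the boundary}
It suffices to find an admissible function $\psi'$ and a number $0<\epsilon<1$ such that $\psi=\epsilon\psi'$ satisfies
\begin{equation}\label{goal}
f^*(e^\psi\Omega)\ll|z|^2\mu
\end{equation}
near every smooth point of $Y\setminus X^\circ$.
Indeed, $e^\psi\Omega$ defines a metric on $K_{X^\circ}$ with curvature at least $(1-\epsilon)\omega$.
By \eqref{goal}, its plurisubharmonic weights are locally bounded above near these points.
They therefore extend across them, and then across the remaining set of codimension two.

If $\gamma=1$ or $\age(s)\geq1$, then \eqref{goal} follows from Lemma \ref{local} (1), because $\psi\leq0$.
From now on, we assume $\gamma\neq1$ and $\age(s)<1$.
We always have $f^*\Omega\ll\mu$.
Hence, for any function $\psi_1$ and $0<\epsilon<1$,
\begin{equation}\label{power}
f^*(e^{\psi_1}\Omega)\ll|z|^{2a}\mu\quad\Longrightarrow\quad f^*(e^{\epsilon\psi_1}\Omega)\ll|z|^{2a\epsilon}\mu .
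\end{equation}

\subsection{The case of large rank}
In case (1), the number $1/(4\kappa)$ is $q/(8\pi)$, $(m-1)/(12\pi)$ or $(r+1)/(16\pi)$.
It exceeds $1$ by our assumptions.
Choose $1<t<1/(4\kappa)$.
Let $\psi_1$ be given by Proposition \ref{envelope} for the set of all nonzero $\xi\in\calC$ with $\exp\xi\in\Gamma$.

By Lemma \ref{age}, we have $\gamma=\exp\xi$ with $\xi=\xi_0+\nu$ in this set.
Lemma \ref{local} (2) gives $f^*(e^{\psi_1}\Omega)\ll|z|^{2t}\mu$.
By \eqref{power}, the function $\psi=\psi_1/t$ satisfies \eqref{goal}.

\subsection{The case of type $\mathrm{IV}$}
Let $\calR$ be the set of reflections in positive vectors contained in $\widetilde\Gamma$.
It satisfies (R1) and (R2) with $M=2$.
Put $t=6$.
For large $n$, we have $t<1/(4\kappa)=n/(24\pi)$.
Let $\psi_1$ be given by Proposition \ref{envelope} for all nonzero $\xi\in\calC$ with $\exp\xi\in\Gamma$, and let $\psi_2$ be given by Proposition \ref{vanishing}.
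Put $\psi=(\psi_1+\psi_2)/3$.

Take $\xi_0$ from Lemma \ref{age} (2), and put $\xi=\xi_0+\nu$.
Then $\gamma^2=\exp(2\xi)$.
If $\xi\neq0$, Lemma \ref{local} (2) with $\ell=2$ gives $f^*(e^{\psi_1}\Omega)\ll|z|^6\mu$.
If $\xi=0$, then $\nu=0$ and $\gamma$ is the image of a reflection in $\calR$.
In that case, Lemma \ref{local} (3) gives $f^*(e^{\psi_2}\Omega)\ll|z|^6\mu$.
Either estimate implies \eqref{goal}, by \eqref{power}.

\subsection{The case of type $\mathrm I_{p,q}$ with $q\leq25$}
By Lemma \ref{age} (1), we have $s=\exp\xi_0$.
Choose a lift of $\xi_0$ with $b_j,b'_l\geq0$ in \eqref{weights}.
Then
\[
q\sum_jb_j+p\sum_lb'_l=2\pi\age(s)<2\pi,
\]
so the corresponding lift of $s$ satisfies $\sum|\lambda_j-1|\leq2\pi$.
The characteristic polynomial of $\Ad(s)$ equals that of $\Ad(\gamma)$, and its coefficients lie in the trace field.
By Lemma \ref{galois}, there is $M_1=M_1(d)$ such that $s$ has order $e\leq M_1$ and has a lift $g$ with $\dim W_g\leq M_1$.

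If $g$ acted nontrivially on $U_{x_0}^-$, at least $p-M_1$ of the $\alpha_j$ would be nonzero.
Each of them would be at least $1/M_1$, which contradicts $\age(s)<1$ for large $p$.
Hence $W_g$ is positive definite.

Let $\calR$ be the set of all $g\in\widetilde\Gamma\setminus\{1\}$ such that $W_g$ is positive definite of dimension at most $M_1$.
An element of $\widetilde\Gamma$ acting trivially on $W_g^\perp$ has finite order, by discreteness.
Its order is bounded by Lemma \ref{galois} with $A=2M_1$.
Thus $\calR$ satisfies (R1) and (R2) for some $M=M(d)\geq M_1$.

Put $t=3M$.
For large $p$, we have $t<(p+q)/(16\pi)$.
By the last part of Lemma \ref{norm}, Proposition \ref{envelope} applies to the set of nonzero nilpotent $\xi\in\calC$ with $\exp\xi\in\Gamma$.
Let $\psi_1$ be the resulting function, let $\psi_2$ be given by Proposition \ref{vanishing}, and put $\psi=(\psi_1+\psi_2)/3$.

If $\nu\neq0$, then $\exp(e\nu)=\gamma^e$ lies in $\Gamma$.
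Lemma \ref{local} (2), applied with $0$ in place of $\xi_0$ and with $\ell=e$, gives $f^*(e^{\psi_1}\Omega)\ll|z|^6\mu$.
If $\nu=0$, then $\gamma=s$ is the image of an element of $\calR$, and Lemma \ref{local} (3) gives $f^*(e^{\psi_2}\Omega)\ll|z|^6\mu$.
In both cases, \eqref{goal} follows from \eqref{power}.
This proves Theorem \ref{main}.\qed

\end{document}
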